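# Automorphisms of the free skew-field in two variables

Claude

*Autonomous unpublished manuscript*

## Introduction

Quasideterminants of matrices with formal entries are elements of free skew-fields, and so are the formulas built from them (see [GR, GRW]). An invertible change of variables in such formulas is an automorphism of a free skew-field. These automorphisms are the birational transformations of noncommutative geometry. The problem of describing them goes back to Cohn (see [C1, MU]). To our knowledge it has been open even for two variables.

For other free objects with two generators the answer is known. Nielsen [N] found the automorphisms of the free group. Czerniakiewicz [Cz] and Makar-Limanov [ML] proved that the free associative algebra has the same automorphism group as the polynomial ring. Makar-Limanov and Umirbaev [MU] proved that the automorphism group of the free Poisson field is the plane Cremona group $\mathrm{Cr}_2(k)$.

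For skew-fields there was a result in one direction. Following a suggestion of Kontsevich (see also [K]), Usnich [U] showed that plane Cremona transformations can be lifted to noncommuting variables, and that the relations among them survive up to conjugation. This leaves open whether there are noncommutative transformations of other kinds. An automorphism might be undefined on commuting variables, or it might act trivially on them without being inner.

We show here that, up to conjugation, there are no others. Let $U$ be the free skew-field in two variables over a perfect field $k$. Theorems 4.4 and 4.6 give an exact sequence
$$
1\longrightarrow U^*/k^*\longrightarrow \operatorname{Aut}U\longrightarrow \mathrm{Cr}_2(k)\longrightarrow 1 .
$$
If $k$ is algebraically closed, then $\operatorname{Aut}U$ is generated by inner automorphisms, affine substitutions, and the two substitutions
$$
(x,y)\mapsto(x^{-1},y),\qquad (x,y)\mapsto (x,yx).
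$$
This is a noncommutative Noether–Castelnuovo theorem. Over $\mathbb Q$, in contrast, there are wild automorphisms (Corollary 4.7).

The proof uses a construction known from quaternionic linear algebra. Ojanguren and Sridharan [OS] attached to two noncommuting elements of a skew-field $D$ a non-free projective module of rank one over $D[s,t]$. For quaternions, Knus, Parimala and Sridharan [KPS] related such modules to bundles on the projective plane. We prove that the module still determines the pair up to conjugation after all nonzero polynomials in $s,t$ over $k$ are inverted. We then deduce from the Jacobian matrix that all pairs of free generators of $U$ give the same module, up to a change of $s,t$. Bachmuth [Ba] used Jacobian matrices in a related way for the free metabelian group of rank two.

We do not treat three or more variables. There the automorphism $(x,y,z)\mapsto (x,y,(xy-yx)z)$ already fails to induce a Cremona transformation.

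## I. Preliminary

Rings are algebras over a commutative field $k$. Homomorphisms and derivations are $k$-linear, and $\otimes$ between algebras is taken over $k$. The opposite of a ring $A$ is denoted by $A^\circ$. We set $K=k(s,t)$, where $s,t$ are commuting indeterminates, and $\mathrm{Cr}_2(k)=\operatorname{Aut}K$.

### 1.1. The free skew-field

An $n\times n$-matrix over the free algebra $k\langle x,y\rangle$ is *full* if it is not a product of an $n\times(n-1)$-matrix and an $(n-1)\times n$-matrix. We use the following standard properties of the free skew-field $U=U_k$ (see [C1, C2]).

i) The center of $U$ is $k$. A square matrix over $k\langle x,y\rangle$ is invertible over $U$ if and only if it is full. Every element of $U$ is an entry of the inverse of such a matrix. A ring homomorphism on $k\langle x,y\rangle$ which makes all full matrices invertible extends uniquely to $U$.

ii) A homomorphism from $k\langle x,y\rangle$ to a skew-field $E$ extends to a *specialization*. This is a homomorphism $\iota:U_0\to E$, defined on a local subring $U_0\subset U$, whose kernel is the maximal ideal. In particular, a matrix over $k\langle x,y\rangle$ which becomes invertible over $E$ is invertible over $U_0$.

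iii) (Amitsur [Am].) Suppose that $E$ has an infinite center and is infinite-dimensional over it. Then every full matrix becomes invertible for some values of $x,y$ in $E$.

iv) (Lewin [L].) Let $F$ be the free group on $x,y$. Then $U$ is the universal skew-field of fractions of $k[F]$. It coincides with the skew-field generated by $k[F]$ in the Malcev–Neumann series $k((F))$.

Automorphisms of $k\langle x,y\rangle$ and of $F$ therefore extend to $U$. The image of $(x,y)$ under an automorphism of $U$ is called a *free pair*. Two pairs $(a,b)$ and $(a',b')$ in a skew-field are *conjugate* if $a'=uau^{-1}$ and $b'=ubu^{-1}$ for some $u\ne0$.

### 1.2. Elementary transformations

**Definition 1.1.** The *elementary transformations* of a pair $(a,b)$ are the invertible affine substitutions with coefficients in $k$ and the substitutions
$$
(a,b)\mapsto(a^{-1},b),\qquad (a,b)\mapsto(a,ba). \tag{1.1}
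$$
A *word* is a finite sequence of elementary transformations.

A word $\tau$ can be applied to any noncommuting pair in a skew-field. It can also be applied to any algebraically independent pair in a commutative field. In both cases the result $\tau(a,b)$ is a pair of the same kind.

Each word defines automorphisms $\tau_U$ of $U$ and $\tau_K$ of $K$, which send $(x,y)$ to $\tau(x,y)$ and $(s,t)$ to $\tau(s,t)$. If $\tau$ is $\tau'$ followed by $\tau''$, then $\tau_U=\tau'_U\tau''_U$ and $\tau_K=\tau'_K\tau''_K$.

**Examples 1.2.**

1) The two substitutions (1.1), applied in turn, give $(a^{-1},ba^{-1})$. One more inversion gives $(a,ba^{-1})$. Thus every word can be undone by a word.

2) Inversions and interchanges of the two entries give $(a^{-1},b^{-1})$.

3) The word
$$
(a,b)\mapsto(a,ba)\mapsto(a,a^{-1}b^{-1})\mapsto(a,a^{-1}b^{-1}a)\mapsto(a,a^{-1}ba)
$$
is trivial on $K$. On $U$ it is a nontrivial inner automorphism.

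By the theorem of Noether and Castelnuovo (see [KSC]), the Cremona group over an algebraically closed field is generated by $\mathrm{PGL}_3(k)$ and $(s^{-1},t^{-1})$. The group $\mathrm{PGL}_3(k)$ is generated by the affine substitutions and $(s^{-1},ts^{-1})$. So their theorem takes the following form.

**Theorem 1.3.** *If $k$ is algebraically closed, then every automorphism of $K$ equals $\tau_K$ for some word $\tau$.*

### 1.3. Jacobian matrices

Set $U^e=U\otimes U^\circ$ and $\delta(z)=z\otimes1-1\otimes z\in U^e$. The next statement is the usual chain rule (compare [DL]).

**Proposition 1.4.** *For every free pair $(x',y')$ there is a matrix $J\in \mathrm{GL}_2(U^e)$ such that*
$$
\binom{\delta(x')}{\delta(y')}=J\binom{\delta(x)}{\delta(y)}. \tag{1.2}
$$

*Proof.* Regard left $U^e$-modules as $U$-bimodules. For such a module $M$, let $U\oplus M$ be the ring in which $M^2=0$. For any $m_1,m_2\in M$ the substitution $x\mapsto x+m_1$, $y\mapsto y+m_2$ makes all full matrices invertible, since they are invertible modulo $M$. By i), there is a unique derivation $U\to M$ with values $m_1,m_2$ at $x,y$.

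This means that the target of the universal derivation $d$ is a free left $U^e$-module with basis $dx,dy$. For the same reason $dx',dy'$ is a basis. Hence $\binom{dx'}{dy'}=J\binom{dx}{dy}$ with $J$ invertible. The map $\delta:U\to U^e$ is a derivation, so it satisfies the same relation. $\square$

## II. Modules of noncommuting pairs

From here through subsection 4.2, the field $k$ is algebraically closed. Let $D$ be a skew-field over $k$. Modules are right modules, and matrices act on columns from the left.

### 2.1. Definition and elementary properties

**Lemma 2.1.** *If $L$ is a finitely generated field extension of $k$, then $D\otimes L$ is a Noetherian domain.*

*Proof.* Write $L$ as the field of fractions of a finitely generated commutative domain $C$. The ring $D\otimes C$ is a quotient of a polynomial ring over $D$, so it is Noetherian. Given two nonzero elements of $D\otimes C$, the Nullstellensatz provides a homomorphism $C\to k$ under which both have nonzero images in $D$. Their product is therefore nonzero. Both properties pass to the central localization $D\otimes L$. $\square$

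By a *line module* over a ring $A$ we mean a module isomorphic to $A^2/\kappa A$, where the column $\kappa$ has a left inverse. Such a module is a direct summand of $A^2$.

If $A$ is a Noetherian domain, a line module embeds in its extension to the skew-field of fractions of $A$, and this extension has dimension one. Therefore *every nonzero homomorphism between line modules over a Noetherian domain is injective*.

Let $a,b\in D$ be noncommuting elements, and let $p,q$ lie in a commutative $k$-algebra $C$. In $D\otimes C$ one has
$$
(b-q)(a-p)-(a-p)(b-q)=ba-ab, \tag{2.1}
$$
and the right-hand side is invertible. So the column $\binom{a-p}{b-q}$ has a left inverse. This is the observation of [OS].

**Definition 2.2.** For a noncommuting pair $a,b\in D$ and for $p,q\in K$, let $Q(a,b;p,q)$ be the line module over $D\otimes K$ defined by the column $\binom{a-p}{b-q}$.

**Proposition 2.3.** *The isomorphism class of $Q(a,b;p,q)$ does not change when $(a,b)$ is replaced by a conjugate pair. If $p,q$ are algebraically independent, it does not change when the same word is applied to $(a,b)$ and to $(p,q)$.*

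*Proof.* Conjugation replaces the column $\kappa$ by $u\kappa u^{-1}$. An affine substitution multiplies $\kappa$ by its linear part. The substitutions (1.1) multiply $\kappa$ by the invertible matrices
$$
\begin{pmatrix}-p^{-1}a^{-1}&0\\0&1\end{pmatrix},\qquad
\begin{pmatrix}1&0\\ b&p\end{pmatrix}. \qquad\square
$$

### 2.2. Removing a central denominator

The next lemma is the place where rank one, and hence the number of variables, matters. We will apply it to curves on a surface and to a deformation parameter.

**Lemma 2.4.** *Let $\pi$ be a central non-zero-divisor of a ring $A$. Suppose that $\bigcap_n\pi^nA=0$ and that $A/\pi A$ is a Noetherian domain. Let $Q,Q'$ be line modules over $A$, and let*
$$
\alpha:Q[\pi^{-1}]\to Q'[\pi^{-1}]
$$
*be an isomorphism. Then there is a unique integer $n$ such that $\pi^{-n}\alpha$ maps $Q$ isomorphically onto $Q'$.*

*Proof.* Since $Q$ and $Q'$ are summands of $A^2$, the group $\operatorname{Hom}(Q,Q')$ is a summand of the module of $2\times2$-matrices over the center of $A$. It has no $\pi$-torsion, and none of its nonzero elements is divisible by all powers of $\pi$. Its reduction modulo $\pi$ is $\operatorname{Hom}(Q/\pi Q,Q'/\pi Q')$. The same holds with $Q$ and $Q'$ interchanged.

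So we can write $\alpha=\pi^n\alpha_0$ and $\alpha^{-1}=\pi^m\beta_0$, where $\alpha_0:Q\to Q'$ and $\beta_0:Q'\to Q$ are nonzero modulo $\pi$. The reductions of $\alpha_0$ and $\beta_0$ are injective. Hence $\beta_0\alpha_0=\pi^{-n-m}$ is an endomorphism of $Q$ which is nonzero modulo $\pi$. This forces $n+m=0$, and then $\beta_0=\alpha_0^{-1}$. Uniqueness follows from $\pi Q'\neq Q'$. $\square$

## III. Bundles on the projective plane

### 3.1. Line bundles over a skew-field

Let $Z$ be a smooth irreducible projective surface over $k$, and set $\mathcal O_D=D\otimes\mathcal O_Z$. A *$D$-line bundle* on $Z$ is a sheaf of right $\mathcal O_D$-modules which is locally the cokernel of a left invertible column $\mathcal O_D\to\mathcal O_D^2$. It need not be locally free over $\mathcal O_D$. Such bundles can be pulled back along morphisms and twisted by divisors. The stalk at the generic point is a line module over $D\otimes k(Z)$.

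**Proposition 3.1.** *If two $D$-line bundles $\mathcal Q,\mathcal Q'$ have isomorphic stalks at the generic point, then $\mathcal Q'\cong\mathcal Q(\Delta)$ for a divisor $\Delta$ on $Z$.*

*Proof.* Let $\alpha$ be an isomorphism of the generic stalks. For an irreducible curve $\Gamma\subset Z$, take $A=D\otimes\mathcal O_{Z,\Gamma}$ and let $\pi$ be a local equation of $\Gamma$. The ring $A/\pi A=D\otimes k(\Gamma)$ is a Noetherian domain by Lemma 2.1. So Lemma 2.4 gives an integer $n_\Gamma$.

Both $\alpha$ and $\alpha^{-1}$ are regular on a dense open set, so almost all $n_\Gamma$ vanish. Set $\Delta=\sum n_\Gamma\Gamma$. Then $\alpha:\mathcal Q(\Delta)\to\mathcal Q'$ and its inverse are regular at the generic point of every curve.

Locally both sheaves are summands of $\mathcal O_D^2$, so these two maps are given by matrices over $D\otimes k(Z)$. Expand the entries in a basis of $D$ over $k$. The coefficients are rational functions without poles along curves. They are regular because $Z$ is smooth. $\square$

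Let $s_0,s_1,s_2$ be homogeneous coordinates on $\mathbb P^2$. For a noncommuting pair $a,b\in D$, set $\xi=(\xi_0,\xi_1,\xi_2)^T=(1,a,b)^T$. Define $\mathcal Q_{a,b}$ by the sequence
$$
0\to\mathcal O_D\oplus\mathcal O_D(-1)\to\mathcal O_D^3\to\mathcal Q_{a,b}\to0, \tag{3.1}
$$
in which the first map has columns $\xi$ and $(s_0,s_1,s_2)^T$.

On the chart $s_i\ne0$, the quotient of $\mathcal O_D^3$ by the second column is $\mathcal O_D^2$. The image of $\xi$ in it has entries
$$
(\xi_j\xi_i^{-1}-s_j/s_i)\,\xi_i,\qquad j\ne i .
$$
The two elements $\xi_j\xi_i^{-1}$ generate the same skew-field as $a,b$, so they do not commute. By (2.1), this column has a left inverse. Thus (3.1) is exact and locally split, and $\mathcal Q_{a,b}$ is a $D$-line bundle.

Suppose that $k(Z)=K$ and that $f:Z\to\mathbb P^2$ is a morphism given by $(1:p:q)$. The computation on the chart $s_0\neq0$ shows that the generic stalk of $f^*\mathcal Q_{a,b}$ is $Q(a,b;p,q)$. The morphism $f$ need not be dominant.

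### 3.2. Recovering a pair from its module

In this subsection $(a,b)$ and $(a',b')$ are noncommuting pairs in $D$.

**Proposition 3.2.** *Let $p,q\in K$. If $Q(a,b;s,t)\cong Q(a',b';p,q)$, then $k(p,q)=K$.*

*Proof.* Blowing up points of the plane, we obtain a surface $Z$ on which $f=(1:s:t)$ and $f'=(1:p:q)$ are morphisms. Let $H$ and $H'$ be the pullbacks of the class of a line under $f$ and $f'$. Then $H^2=1$. By Proposition 3.1,
$$
f'^*\mathcal Q_{a',b'}\cong (f^*\mathcal Q_{a,b})(\Delta).
$$

The cohomology groups of an $\mathcal O_D$-module are right vector spaces over $D$. Let $\chi_D$ be the alternating sum of their dimensions. For a divisor $N$, the number $\chi_D(\mathcal O_D(N))$ is the usual Euler characteristic $\chi(N)$. The sequence (3.1) remains exact after pullback and twisting. Together with the Riemann–Roch formula, it gives
$$
\chi_D\big((f^*\mathcal Q_{a,b})(N)\big)=2\chi(N)-\chi(N-H)=\chi(N+H)-H^2 .
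$$
The same holds for $f'$. Therefore, for all $N$,
$$
\chi(N+H')-H'^2=\chi(N+\Delta+H)-H^2 . \tag{3.2}
$$

By Riemann–Roch, (3.2) implies that $N\cdot(H'-\Delta-H)$ does not depend on $N$. So $H'$ is numerically equivalent to $\Delta+H$. The two Euler characteristics in (3.2) are then equal, and $H'^2=H^2=1$. Thus $f'$ is dominant of degree one. $\square$

**Proposition 3.3.** *If $Q(a,b;s,t)\cong Q(a',b';s,t)$, then $(a,b)$ and $(a',b')$ are conjugate.*

*Proof.* In the preceding proof we can take $Z=\mathbb P^2$ and $f=f'=\mathrm{id}$. Then $\Delta$ has degree zero, so $\mathcal Q_{a,b}\cong\mathcal Q_{a',b'}$.

Let $\mathcal T=\mathcal O^3/\mathcal O(-1)$ be the twisted tangent bundle of the plane. It satisfies
$$
H^0(\mathcal T)=k^3,\qquad \operatorname{End}\mathcal T=k,\qquad H^1(\mathcal T^\vee)=H^1(\Omega^1(1))=0 .
$$
We can rewrite (3.1) as
$$
0\to\mathcal O_D\xrightarrow{\ \xi\ }D\otimes\mathcal T\to\mathcal Q_{a,b}\to0 ,
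$$
and similarly for $\xi'=(1,a',b')^T$.

Consider the surjection $D\otimes\mathcal T\to\mathcal Q_{a,b}\cong\mathcal Q_{a',b'}$. The obstruction to lifting it to an endomorphism of $D\otimes\mathcal T$ lies in $D\otimes H^1(\mathcal T^\vee)=0$. A lift belongs to $D\otimes\operatorname{End}\mathcal T=D$, so it is left multiplication by some $u\neq0$.

The lift maps the subsheaf $\xi\mathcal O_D$ into $\xi'\mathcal O_D$. Taking global sections, we get $u\xi=\xi'w$ in $D^3$ for some $w\in D$. The first coordinate gives $w=u$. The other two give $ua=a'u$ and $ub=b'u$. $\square$

These propositions describe all isomorphisms between our modules.

**Theorem 3.4.** *For $p,q\in K$ the following conditions are equivalent.*

a) *$Q(a,b;s,t)\cong Q(a',b';p,q)$.*

b) *There is a word $\tau$ such that $\tau(s,t)=(p,q)$ and $\tau(a,b)$ is conjugate to $(a',b')$.*

*If they hold, then $\tau(a,b)$ is conjugate to $(a',b')$ for every word with $\tau(s,t)=(p,q)$.*

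*Proof.* Condition b) implies a) by Proposition 2.3. Assume a). By Proposition 3.2 and Theorem 1.3, there is a word with $\tau(s,t)=(p,q)$. For any such word,
$$
Q(\tau(a,b);p,q)\cong Q(a,b;s,t)\cong Q(a',b';p,q).
$$
Now apply Proposition 3.3 with the generators $p,q$ of $K$ in place of $s,t$. $\square$

**Corollary 3.5.** *If $\tau(s,t)=(s,t)$, then $\tau(a,b)$ is conjugate to $(a,b)$ for every noncommuting pair in every skew-field over $k$.*

For free variables, Corollary 3.5 is essentially the theorem of Usnich [U].

## IV. Automorphisms of the free skew-field

### 4.1. Almost commutative specializations

We would like to replace the second tensor factor in (1.2) by commuting variables. This cannot be done directly, because $x'$, $y'$ and $J$ may involve expressions such as $(xy-yx)^{-1}$. We use variables which commute modulo a parameter.

Let $R$ be the skew polynomial ring over the local ring $k[h]_{(h)}$ with generators $S,T$ and relation
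$$
TS=(1+h)ST .
$$
It is a Noetherian domain, $h$ is central, $\bigcap h^nR=0$, and $R/hR=k[s,t]$. Hence the $h$-adic order is a valuation on $R$. It extends to the skew-field of fractions $E$ of $R$. Let $O\subset E$ be the valuation ring. Every nonzero element of $E$ is a power of $h$ times a unit of $O$, and $O/hO=K$. The image in $K$ of an element of $O$ is called its *residue*.

The center of $E$ contains the infinite field $k(h)$. The elements $S^n$ are eigenvectors of conjugation by $T$ with distinct central eigenvalues $(1+h)^n$. So $E$ is infinite-dimensional over its center, and iii) applies to it.

**Lemma 4.1.** *For every finite set $\Sigma\subset U$ there is a specialization $\iota:U_0\to E$ such that $\Sigma\subset U_0$ and $\iota(x),\iota(y)$ are elements of $O$ with residues $s,t$.*

*Proof.* Taking a direct sum of matrices, we find one full matrix $M$ such that all elements of $\Sigma$ are entries of $M^{-1}$. By iii), $M(X,Y)$ is invertible for some $X,Y\in E$. For a central variable $\lambda$, set
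$$
M_\lambda=M\big(S+\lambda(X-S),\ T+\lambda(Y-T)\big).
$$

The Euclidean algorithm in $E[\lambda]$ brings $M_\lambda$ to triangular form by invertible row operations. The diagonal entries are nonzero, because $M_1$ is invertible. Each of them has only finitely many roots in the center of $E$. Hence $M_\lambda$ is invertible at $\lambda=h^n$ for all large $n$.

For large $n$ we also have $h^n(X-S),\,h^n(Y-T)\in hO$. It remains to apply ii). $\square$

Call a rational expression in $x,y$ *regular* if it is defined at the commuting pair $(s,t)$.

**Lemma 4.2.** *If two regular expressions define conjugate elements of $U$, then they have the same value at $(s,t)$.*

*Proof.* Let $r'=uru^{-1}$, and choose $\iota$ as in Lemma 4.1 with $u,u^{-1}\in U_0$.

By induction on its length, a regular expression $r$ defines an element of $U_0$, and $\iota(r)$ is an element of $O$ with residue $r(s,t)$. Indeed, if the residue is nonzero, then $r$ is invertible in $U_0$ and $\iota(r)$ is invertible in $O$.

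The element $\iota(u)$ is a central element times a unit of $O$. Since $K$ is commutative, conjugation by $\iota(u)$ does not change residues. $\square$

**Proposition 4.3.** *Let $(x',y')$ be a free pair. After replacing one or both of its entries by their inverses if necessary, there are $p,q\in K$ such that*
$$
Q(x,y;s,t)\cong Q(x',y';p,q)
$$
*as modules over $U\otimes K$.*

*Proof.* Each of the four free pairs $(x'^{\pm1},y'^{\pm1})$ has a matrix $J$ as in Proposition 1.4. Write the entries of these matrices and of their inverses as finite sums of elementary tensors. Let $\Sigma$ consist of all second factors of these tensors together with $x'^{\pm1},y'^{\pm1}$. Choose $\iota$ by Lemma 4.1.

Inverting $x'$ or $y'$ if necessary, we may assume that $\iota(x'),\iota(y')\in O$. Let $p,q$ be their residues.

Apply $1\otimes\iota$ to (1.2). We obtain $\kappa'=J\kappa$ with $J\in\mathrm{GL}_2(U\otimes E^\circ)$, where
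$$
\kappa=\binom{x\otimes1-1\otimes\iota(x)}{y\otimes1-1\otimes\iota(y)},\qquad
\kappa'=\binom{x'\otimes1-1\otimes\iota(x')}{y'\otimes1-1\otimes\iota(y')}
$$
are columns over $U\otimes O^\circ$.

Let $A$ be the $h$-adic completion of $U\otimes O^\circ$. Then $h$ is a central non-zero-divisor of $A$, $\bigcap h^nA=0$, and $A/hA=U\otimes K$. By (2.1), both columns have left inverses modulo $h$. Since $A$ is complete, they have left inverses over $A$. Thus $A^2/\kappa A$ and $A^2/\kappa'A$ are line modules.

The ring $U\otimes E^\circ=(U\otimes O^\circ)[h^{-1}]$ maps to $A[h^{-1}]$. So $J$ gives an isomorphism of these line modules after $h$ is inverted. By Lemma 2.4 they are isomorphic over $A$. Their reductions modulo $h$ are $Q(x,y;s,t)$ and $Q(x',y';p,q)$. $\square$

**Remark.** We do not claim that a multiple of $J$ by a power of $h$ is invertible over $A$. Only the map it induces on the line modules is rescaled.

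### 4.2. The noncommutative Noether–Castelnuovo theorem

We can now prove the main result.

**Theorem 4.4.** *Let $k$ be an algebraically closed field of any characteristic.*

a) *Every automorphism of $U$ is the product of an inner automorphism and $\tau_U$ for some word $\tau$.*

b) *The automorphism $\tau_U$ is inner if and only if $\tau_K=1$.*

c) *There is an exact sequence*
$$
1\longrightarrow U^*/k^*\longrightarrow\operatorname{Aut}U\xrightarrow{\ \gamma\ }\mathrm{Cr}_2(k)\longrightarrow1 \tag{4.1}
$$
*in which $U^*$ acts by conjugation and $\gamma(\tau_U)=\tau_K$.*

d) *If $\varphi(x)$ is given by a regular expression $r$, then $\gamma(\varphi)(s)=r(s,t)$. The same holds for $y$ and $t$.*

*Proof.* a) Apply Proposition 4.3 to the pair $(\varphi(x),\varphi(y))$, and then Theorem 3.4 with $D=U$. After possible inversions of its entries, this pair is conjugate to $\tau(x,y)$ for a word $\tau$. Inversions commute with conjugation, so they can be included in $\tau$.

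b) If $\tau_K=1$, then $\tau_U$ is inner by Corollary 3.5. The converse follows from Lemma 4.2, since both entries of $\tau(x,y)$ are regular expressions.

c) By a) and b), the rule $\tau_U\mapsto\tau_K$ defines an injective homomorphism from the group of outer automorphisms of $U$ to $\mathrm{Cr}_2(k)$. It is surjective by Theorem 1.3. The group of inner automorphisms is $U^*/k^*$ by i).

d) By a), $r$ is conjugate to the first entry of $\tau(x,y)$, where $\tau_K=\gamma(\varphi)$. Apply Lemma 4.2. $\square$

**Example 4.5.** Let $v=y-x$ be the Vandermonde quasideterminant of $x,y$, and set $z=vyv^{-1}$. By the noncommutative Vieta theorem [GR], $(\lambda-z)(\lambda-x)$ is the monic quadratic polynomial with right roots $x$ and $y$.

The substitution $(x,y)\mapsto(x,z)$ is birational on pairs of matrices of every size. Indeed, $v^{-1}$ is recovered from the linear equation $v^{-1}z-xv^{-1}=1$.

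Nevertheless it is not an automorphism of $U$. It is the identity on commuting variables, so by Theorem 4.4 it would have to be inner. It would then preserve $\operatorname{tr}(xy)$ on generic matrices of some size at least two. But
$$
\operatorname{tr}(xz)-\operatorname{tr}(xy)=\operatorname{tr}(yvyv^{-1})-\operatorname{tr}(y^2),
$$
which is not identically zero.

### 4.3. Perfect ground fields

**Theorem 4.6.** *The exact sequence (4.1), with property d), exists over every perfect field $k$.*

*Proof.* Let $C$ be a finite-dimensional division algebra over $k$. By iv), $C\otimes U_k$ embeds in the skew-field $C((F))$. It is a domain of finite dimension over $U_k$, hence a skew-field. Taking $C$ commutative and using iv) again, we get $U_{k'}=k'\otimes U_k$ for every finite extension $k'$. The same then holds for $k'=\bar k$.

The Galois group acts on words through their coefficients, and $\gamma$ over $\bar k$ commutes with this action. So extension of scalars gives a homomorphism $\gamma:\operatorname{Aut}U_k\to\mathrm{Cr}_2(k)$ with property d).

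Two pairs in $U_k$ which are conjugate over $\bar k$ are conjugate over $k$. To see this, expand a solution of $ua=a'u$, $ub=b'u$ in a basis of $\bar k$ over $k$, and take a nonzero coefficient. Thus the kernel of $\gamma$ is the group of inner automorphisms.

Now let $g\in\mathrm{Cr}_2(k)$. It is given by a word with coefficients in a finite Galois extension $k'$. Let $G$ be the Galois group and $n$ its order. The word gives a free pair $(x',y')$ in $U'=U_{k'}$. For $\sigma\in G$, the pair $(\sigma x',\sigma y')$ is another lift of $g$. By Theorem 4.4 and the preceding paragraph applied to $k'$, there is a nonzero $u_\sigma\in U'$ such that
$$
u_\sigma\,\sigma(x')=x'u_\sigma,\qquad u_\sigma\,\sigma(y')=y'u_\sigma .
$$

The element $u_\sigma$ is unique up to the center $k'$. Hence $u_\sigma\sigma(u_\rho)=c_{\sigma,\rho}u_{\sigma\rho}$ for a $2$-cocycle $c$ with values in $k'^*$. Let $B$ be the corresponding crossed product, a central simple $k$-algebra of degree $n$. The operators $z\mapsto u_\sigma\sigma(z)$ make $U'$ a left $B$-module. They commute with right multiplication by $U_k$.

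Write $B=M_r(C)$, where $C$ is a division algebra of degree $e$, so that $n=re$. Since $C\otimes U_k^\circ$ is a skew-field, a simple $B\otimes U_k^\circ$-module has dimension $re^2$ over $U_k$. But $U'$ has dimension $re$. Therefore $e=1$, and $c$ is a coboundary.

After rescaling the $u_\sigma$, our operators form a semilinear action of $G$ on the $k'$-vector space $U'$. By Galois descent it has a nonzero fixed vector $w$. From $u_\sigma\sigma(w)=w$ it follows that $w^{-1}x'w$ and $w^{-1}y'w$ are fixed by $G$. The automorphism of $U'$ defined by this pair commutes with $G$. So it restricts to an automorphism of $U_k$, whose image under $\gamma$ is $g$. $\square$

Call an automorphism of $U$ *tame* if it is a product of inner automorphisms, affine substitutions, and automorphisms fixing $x$ or $y$. Otherwise call it *wild*. Over an algebraically closed field all automorphisms are tame, by Theorem 4.4.

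Lamy and Zimmermann [LZ] proved the following for a perfect field $k$ which has a Galois extension of degree $8$. The group $\mathrm{Cr}_2(k)$ maps onto a nontrivial free product of groups of order two. The kernel contains $\mathrm{PGL}_3(k)$ and the de Jonquières transformations, in particular those fixing $s$ or $t$. By property d), this kernel contains the image of every tame automorphism of $U$. So Theorem 4.6 gives the following.

**Corollary 4.7.** *Over a number field or a finite field, the free skew-field in two variables has wild automorphisms. They become tame over a finite extension of the ground field.*

## V. Anti-involutions

Let $k$ be perfect. Reversing the order of the factors in every product defines an anti-involution $I$ of $U$ which fixes $x$ and $y$. Every anti-automorphism of $U$ has the form $\varphi I$ with $\varphi\in\operatorname{Aut}U$.

**Corollary 5.1.** *The group of all automorphisms and anti-automorphisms of $U$, taken modulo inner automorphisms, is $\mathrm{Cr}_2(k)\times\mathbb Z/2$.*

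*Proof.* It is enough to check that $\gamma(I\varphi I)=\gamma(\varphi)$. We may extend scalars to $\bar k$ and assume that $\varphi=\tau_U$. Then $I\varphi I$ sends $(x,y)$ to the pair obtained by reversing all products in $\tau(x,y)$. The reversed expressions are regular and have the same values at $(s,t)$. Apply Theorem 4.4 d). $\square$
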